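\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\co}{\colon\thinspace}
\newcommand{\TC}{{\sf TC}}
\newcommand{\cat}{{\sf cat}}
\newcommand{\secat}{{\sf secat}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\APL}{A_{\mathrm{PL}}}
\newcommand{\dR}{d_{\mathrm{dR}}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
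\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Topological complexity and localisation]{Topological complexity, localisation and computability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Topological complexity, Lusternik-Schnirelmann category, localisation, Mislin genus, decidability}
\subjclass[2020]{55M30 (Primary); 55P60, 55P62, 55S40 (Secondary)}

\begin{abstract}
We prove that the topological complexity of a simply-connected finite complex is the maximum of the topological complexities of its localisations at the primes, and that it can be computed by an algorithm. The same is true of the Lusternik-Schnirelmann category. In particular, category is an invariant of the Mislin genus of such a complex, which answers a question of McGibbon for this class of spaces.
\end{abstract}

\maketitle

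\section{Introduction}

A motion planner on a space $X$ assigns to each pair of points a path joining them. Farber \cite{Far} measured the unavoidable discontinuity of motion planners by the {\em topological complexity} $\TC(X)$. This is the least number of open sets covering $X\times X$ on each of which the path can be chosen continuously. If one end of the path is held fixed, so that the open sets cover $X$, one obtains the Lusternik-Schnirelmann category $\cat(X)$.

Both numbers are difficult to determine. Lower bounds usually come from cohomology. Upper bounds come from dimension or from geometry, as in Grant's estimates in terms of fibrations and group actions \cite{Gra}. These methods give the answer only when the two bounds happen to meet. For simply-connected spaces there are exact algebraic descriptions after rationalisation \cite{FH}, \cite{Hes}, \cite{Car}, but these discard all torsion. This leaves two basic questions. Can the invariants be determined one prime at a time? Can they be determined by any finite procedure?

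In this paper we answer both questions for simply-connected finite complexes. We write $X_{(p)}$ for the localisation of $X$ at a prime $p$.

\begin{thm}[Theorem \ref{local}]
Let $X$ be a simply-connected finite complex. Then
\[
\TC(X)=\max_p\TC(X_{(p)})\qquad\mbox{and}\qquad\cat(X)=\max_p\cat(X_{(p)}).
\]
\end{thm}

For category this problem goes back to Toomer \cite{Too}; see \cite[Chapter 4]{CLOT} for an account. Apart from the case of co-H-spaces, the best earlier results known to us are inequalities. Cornea \cite{Cor} showed that $\cat(X)\leq 2\max_p\cat(X_{(p)})$. Costoya \cite{Cos} showed that $\cat(X)\leq\max_p\cat(X_{(p)})+1$ when $X$ is rationally a product of odd spheres.

Two spaces lie in the same {\em Mislin genus} if their $p$-localisations are homotopy equivalent for every $p$. McGibbon \cite{McG} asked whether such spaces must have the same category. Roitberg \cite{Roi} found counterexamples among infinite complexes of finite type, leaving the finite case open. We obtain a positive answer which needs only the $p$-completions.

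\begin{cor}[Corollary \ref{genus}]
Let $X$ and $X'$ be simply-connected finite complexes whose $p$-completions are homotopy equivalent for every prime $p$. Then $\TC(X)=\TC(X')$ and $\cat(X)=\cat(X')$.
\end{cor}

The same method answers the second question.

\begin{thm}[Theorem \ref{algorithm}]
There is an algorithm which, given a simply-connected finite simplicial complex $X$, computes $\TC(X)$ and $\cat(X)$.
\end{thm}

Some hypothesis on the fundamental group is needed here. Indeed $\TC(X)=1$ exactly when $X$ is contractible, and contractibility of finite complexes is undecidable by work of Novikov (see the appendix to \cite{Tan}).

The inequality $\TC(X)\leq m+1$ is a lifting problem. Lifting problems with simply-connected fibre are decidable in the stable range \cite{CKV}. Beyond that range, lifting and extension problems can encode arbitrary Diophantine equations, and so they are undecidable in general \cite{CKMVW}, \cite{Man}. The source of the trouble is rational Whitehead products, and the fibre in our problem typically has many of these. Our main task is to show that the resulting equations are nevertheless of a very special kind.

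\begin{thm}[Proposition \ref{equations} and Theorem \ref{retract}]
Given a simply-connected finite complex $X$ and $m\geq1$, one can construct a finite system of polynomial equations over $\Z$ with the following properties.
\begin{enumerate}
\item It has an integer solution if and only if $\TC(X)\leq m+1$.
\item The affine scheme which it defines over $\Q$ is either empty or a retract of an affine space.
\end{enumerate}
The same holds with $\cat$ in place of $\TC$.
\end{thm}

Section 2 sets up the lifting problem. In sections 3 and 4 we filter its rational model by the length of Whitehead products, and show that every solution of the first stage or of any later stage can be continued. Section 5 constructs the equations, and section 6 deduces the results above.

The proof of Proposition \ref{extend} builds on Hess's proof that rational category equals module category \cite{Hes}, \cite[\S29]{FHT}. From there, and from F\'elix and Halperin \cite{FH}, come the bigraded model, the acyclic submodule, and the device of dividing a derivation by a degree. Hess's argument constructs one rational section, in the case of category. We need control of all sections, and for topological complexity as well; Lemmas \ref{projective} and \ref{rigid} supply this. The idea of describing an integral homotopy type by polynomials is taken from Ekedahl \cite{Eke}.

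\section{Topological complexity}

We begin by expressing both invariants in terms of a single lifting problem. As in \cite{Gra}, we count open sets, so that a point has category and topological complexity $1$.

\begin{defn}[\cite{Sch}, \cite{Far}]
The {\em sectional category} of a fibration is the least $k$ such that the base is covered by $k$ open sets, each admitting a continuous section. For a pair $(Y,Y_0)$, let $\mathscr{P}\to Y$ be the fibration of paths in $Y$ starting in $Y_0$, and write $\secat(Y,Y_0)$ for its sectional category. For a path-connected space $X$ we have
\[
\cat(X)=\secat(X,*),\qquad\TC(X)=\secat\big(X\times X,\triangle(X)\big).
\]
\end{defn}

Throughout the paper $(Y,Y_0)$ denotes one of these two pairs. For $m\geq0$, let $E\to Y$ be the fibrewise join of $m+1$ copies of $\mathscr{P}$. Put $\Pi=Y^{m+1}$, and let $T\subseteq\Pi$ consist of the points with at least one coordinate in $Y_0$.

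\begin{lemma}[\cite{Sch}, \cite{GV}]\label{lifting}
Let $X$ be a connected countable CW-complex. Then $E$ is the homotopy pullback of $T\to\Pi$ along the diagonal $Y\to\Pi$, and the following are equivalent:
\begin{enumerate}
\item $\secat(Y,Y_0)\leq m+1$;
\item $E\to Y$ has a section;
\item the diagonal $Y\to\Pi$ is homotopic to a map into $T$.
\end{enumerate}
\end{lemma}

Suppose that $X$ is simply-connected. By the K\"unneth and Mayer-Vietoris theorems, replacing $X$ by $X_{(p)}$ replaces $Y$, $T$ and $\Pi$ by their $p$-localisations. For the same reason, the $p$-completion of the diagram $Y\to\Pi\leftarrow T$ depends only on the $p$-completion of $X$.

When $m=0$ the conditions of the lemma say that $X$ is contractible. For a simply-connected finite complex this is decided by homology, and it holds if and only if all the reduced mod $p$ homology groups vanish. So from now on we assume that $m\geq1$.

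A simplicial set is {\em $1$-reduced} if it has one vertex and no non-degenerate edges.

\begin{lemma}\label{reduced}
Every simply-connected finite simplicial complex is homotopy equivalent to a finite $1$-reduced simplicial set, and one can be found algorithmically.
\end{lemma}
\begin{proof}
The complex is homotopy equivalent to a finite CW-complex with one vertex and no $1$-cells. Filling horns of dimension at least $3$ keeps a simplicial set $1$-reduced. After finitely many such fillings, any given element of $\pi_q$ is represented by a simplicial map from $\Delta^q/\partial\Delta^q$. We can therefore attach the cells one at a time as reduced mapping cones. This proves existence. To find an example, enumerate finite $1$-reduced simplicial sets, together with simplicial maps and homotopies on iterated subdivisions, until a homotopy equivalence appears.
\end{proof}

In sections 3 to 5, $X$ is a finite $1$-reduced simplicial set. Then so are $Y$, $T$ and $\Pi$. We put $n=\dim Y$.

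\section{Rational models}

Here we construct a Sullivan model for $E\to Y$ and establish the properties needed later. We work over $\Q$, and use \cite{FHT} for standard facts of rational homotopy theory. Algebras and modules are differential graded unless otherwise stated. We write $s$ for suspension, $N^\vee$ for the graded dual of $N$, and $\Lambda$ for the free graded commutative algebra.

Let $L$ be a Lie model of $X$ which is free, as a graded Lie algebra, on finitely many generators of positive degree \cite[\S24]{FHT}. Put
\[
(\fg,\fh,\fn)=(L,0,L)\qquad\mbox{or}\qquad(\fg,\fh,\fn)=\big(L\times L,\ \triangle(L),\ 0\times L\big),
\]
according as $Y=X$ or $Y=X\times X$. In both cases $\fg=\fh\ltimes\fn$. The restriction map of Chevalley-Eilenberg algebras
\[
A=C^*(\fg)\longrightarrow B=C^*(\fh)
\]
is a model of $Y_0\subseteq Y$. As graded algebras, $A=B\otimes\Lambda V$ with $V=(s\fn)^\vee$, and the kernel of the restriction map is $K=B\otimes\Lambda^+V$.

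We have $A^0=\Q$ and $A^1=0$. Hence any $A$-module which is free on a bounded-below graded vector space is semifree, so that taking $\Hom_A$ out of it or tensoring with it preserves quasi-isomorphisms. We write $\mathrm{D}(A)$ for the derived category of $A$-modules.

Let $P=U\fg\otimes_{U\fh}\Q$. This is $U\fn$, with $\fn$ acting by left multiplication and $\fh$ by the adjoint action. Its coproduct $\Delta$ and counit $\varepsilon$ are $\fg$-linear. Put $I=\ker\varepsilon$. Then $P=\Q\oplus I$ as an $\fh$-module, though not in general as a $\fg$-module. The dual $O=P^\vee=\Q\oplus\bar O$ is a commutative algebra on which $\fg$ acts by derivations. By the Poincar\'e-Birkhoff-Witt theorem $O=\Lambda(\fn^\vee)$, compatibly with the differential and the action of $\fh$. The natural map
\begin{equation}\label{shapiro}
C^*(\fg;O)=A\otimes O\longrightarrow B
\end{equation}
is a quasi-isomorphism, by Shapiro's lemma. Thus $A\otimes O$ is a relative Sullivan model of $\mathscr{P}\to Y$.

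Let $\Omega(\Delta^m)$ be the algebra of polynomial forms on the simplex with barycentric coordinates $t_0,\ldots,t_m$. Define
\[
J\subseteq\Omega(\Delta^m)\otimes O^{\otimes(m+1)}
\]
to consist of those forms whose restriction to the face $t_i=0$ has $i$-th tensor factor in $\Q\subseteq O$, for every $i$. This is a subalgebra preserved by $\fg$.

\begin{lemma}\label{join}
The $A$-algebra $\cE=C^*(\fg;J)=A\otimes J$ is a model of $E\to Y$.
\end{lemma}
\begin{proof}
For a non-empty set $S\subseteq\{0,\ldots,m\}$, let $\Delta^S$ be the corresponding face, and let $\mathscr{P}^S$ be the fibre product over $Y$ of copies of $\mathscr{P}$ indexed by $S$. The space $E$ is glued from the spaces $\Delta^S\times\mathscr{P}^S$. Choose compatible quasi-isomorphisms $A\to\APL(Y)$ and $A\otimes O\to\APL(\mathscr{P})$. They induce quasi-isomorphisms $A\otimes O^{\otimes S}\to\APL(\mathscr{P}^S)$, natural in $S$, by \cite[\S15]{FHT}. An element of $\cE$ is a compatible family of elements of the algebras $\Omega(\Delta^S)\otimes A\otimes O^{\otimes S}$. So we obtain a map $\cE\to\APL(E)$, and it is a quasi-isomorphism by induction over the faces.
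\end{proof}

Using $O=\Q\oplus\bar O$, we may write
\begin{equation}\label{splitJ}
J=\bigoplus_{S\subseteq\{0,\ldots,m\}}\Omega\Big(\Delta^m,\ \bigcup_{i\in S}\{t_i=0\}\Big)\otimes\bar O^{\otimes S}.
\end{equation}
The relative de Rham complexes here are acyclic, except when $S$ is empty or is the whole set. Put $Z_1=\bar O^{\otimes(m+1)}\,dt_1\cdots dt_m$. Then $\Q\oplus Z_1$ is a subalgebra of $J$ with $Z_1\cdot Z_1=0$, and its inclusion is a quasi-isomorphism for the de Rham differential $\dR$. A left inverse is given by the two maps
\[
\ev\co J\to\Q,\qquad\textstyle\int\co J\to(O/\Q)^{\otimes(m+1)}\cong Z_1.
\]
The first evaluates at a vertex of $\Delta^m$ and at $1\in P$. The second integrates over $\Delta^m$, with total volume $1$. The map $\int$ is $\fg$-linear when $Z_1$ is regarded as the dual of the $\fg$-module $s^mI^{\otimes(m+1)}$.

We give $\cE$ a second grading, called {\em weight}. The elements of $V$ and the forms $dt_i$ have weight $1$, while $B$, $O$ and the $t_i$ have weight $0$. The differential of $\cE$ is $d'+d''$, where $d'$ preserves weight and $d''$ raises it by $1$. Here $d'$ comes from the differential of $B$, the action of $\fh$ and the internal differential of $\fn$. The map $d''$ is the sum of $\dR$ and the Chevalley-Eilenberg differential of the graded Lie algebra $\fn$ with coefficients in $J$.

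Call a linear map {\em equivariant} if it commutes, in the graded sense, with the action of $\fh$ and with the internal differential. Its $B$-linear extension then commutes with $d'$ in the graded sense. The spaces $\Lambda V$ and $J$ are direct sums of suspended Schur functors of the graded vector space $\fn^\vee$. Natural transformations of such functors are equivariant. Since the category of Schur functors over $\Q$ is semisimple, subfunctors have natural complements and acyclic complexes have natural contractions.

\begin{lemma}\label{acyclic}
There is an acyclic $A$-submodule $\cI\subseteq\cE$ which lies in weights $\geq m$ and contains all elements of weight $>m$.
\end{lemma}
\begin{proof}
Grade $\Lambda V\otimes J$ by polynomial degree in $\fn^\vee$. Then $d''=d''_0+d''_+$, where $d''_+$ raises polynomial degree and $d''_0$ is the differential obtained by making the bracket of $\fn$ zero. The map $d''_0$ is a natural transformation of Schur functors.

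We claim that $d''_0$ has no cohomology in weights $>m$. For this we may suppose $\fn$ abelian. By (\ref{splitJ}), integration over all the faces is an $\fn$-linear quasi-isomorphism from $J$ to the complex $\bigoplus_{S\neq\emptyset}O^{\otimes S}$, in which $O^{\otimes S}$ has weight $|S|-1\leq m$. Each $P^{\otimes S}$ is a free $U\fn$-module, so the Chevalley-Eilenberg cohomology of $\fn$ with coefficients in $O^{\otimes S}$ is concentrated in word length $0$. The claim follows.

Let $\cI_0\subseteq\Lambda V\otimes J$ be the sum of all weights $>m$ and a natural complement to $\ker d''_0$ in weight $m$. Then $(\cI_0,d''_0)$ has a natural contraction $h$. The subspace $\cI=B\otimes\cI_0$ is closed under the differential and under multiplication by $A$. On $\cI$ we have $dh+hd=1+d''_+h+hd''_+$. Polynomial degree is bounded in each cohomological degree, so this null-homotopic map is invertible. Hence $\cI$ is acyclic.
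\end{proof}

Let $F=\bigoplus_{k\geq1}F_k$ be the free graded Lie algebra on the $\fg$-module $F_1=s^{m-1}I^{\otimes(m+1)}$, graded by bracket length. Put
\[
Z_k=(sF_k)^\vee,\qquad Z=\bigoplus_{k\geq1}Z_k.
\]
This agrees with our earlier definition of $Z_1$. The space $Z_k$ lies in degrees $>2k$, and we assign it weight $k(m-1)+1$. The {\em length} of a monomial in $A\otimes\Lambda Z$ is the sum of the indices $k$ of its factors from $Z$.

The quadratic differential $\delta$ on $\Lambda Z$ dual to the bracket preserves length and raises weight by $1$. As $F$ is free, the composite
\[
\psi_0\co(\Lambda Z,\delta)\longrightarrow(\Q\oplus Z_1,0)\subseteq(J,\dR)
\]
is a quasi-isomorphism. It is a natural transformation of Schur functors, so its mapping cone has an equivariant contraction.

\begin{prop}\label{model}
There are a differential $D=d'+D''$ on $\cM=A\otimes\Lambda Z$ extending that of $A$, and a weight-preserving quasi-isomorphism of $A$-algebras $\psi\co\cM\to\cE$ congruent to $\psi_0$ modulo $K$, with the following properties. For $z\in Z_k$, the element $D''z$ lies in $\Lambda(V\oplus Z)$, and
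\begin{enumerate}
\item each of its monomials has at least two factors and has length at most $k$;
\item each of its monomials of length less than $k$ has at least $m+1$ factors;
\item its component in $V\otimes Z_k$ is given by the action of $\fn$ on $Z_k$.
\end{enumerate}
\end{prop}
\begin{proof}
We construct an equivariant derivation $D''$ of $\Lambda V\otimes\Lambda Z$ of weight $1$, equal to $d''$ on $V$, and an equivariant map of $\Lambda V$-algebras $\psi$ to $\Lambda V\otimes J$ of weight $0$. Start with $\delta$ and $\psi_0$ on $Z$. Suppose that the equations
\[
(D'')^2=0,\qquad d''\psi-\psi D''=0
\]
hold modulo $\Lambda^{\geq a}V$, where $a\geq1$. Their components of word length $a$ in $V$ are derivations
\[
\alpha\co\Lambda Z\to\Lambda^aV\otimes\Lambda Z,\qquad\beta\co\Lambda Z\to\Lambda^aV\otimes J,
\]
the second along $\psi_0$. They satisfy $[\delta,\alpha]=0$ and $\dR\beta+\beta\delta=-\psi_0\alpha$. So they form a cocycle in the mapping cone of the map induced by $\psi_0$ on complexes of equivariant derivations.

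Restriction to the subalgebras $\Lambda Z_{\leq k}$ presents this cone as the limit of a tower of surjections. The kernels are the complexes of equivariant linear maps $Z_k\to\Lambda^aV\otimes\mathrm{cone}(\psi_0)$, and these are contractible. Hence the cone is acyclic, and we can correct $D''$ and $\psi$ by terms of word length $a$ so that the equations hold modulo $\Lambda^{\geq a+1}V$. For reasons of weight the process stops on each $Z_k$. Now tensor with $B$. Filtering by degree in $A$ shows that $\psi$ is a quasi-isomorphism.

Consider a monomial of $D''z$ with $r$ factors and length $j$. Comparing weights gives
\[
r-2=(k-j)(m-1).
\]
If there is no factor from $V$ then the monomial comes from $\delta$, and $r=2$. A single element of $V$ has the wrong weight. Thus $r\geq2$. This proves (2), and it proves (1) when $m\geq2$.

For any $m$, the component $Z\to V\otimes Z$ of $D''$ anticommutes with $\delta$. So it assigns a derivation of $F$ to each element of $\fn$. A derivation cannot decrease bracket length, which gives (1) when $m=1$. The length-preserving part of a derivation is determined by its effect on $F_1$. To find this effect, take $z\in Z_1$ and apply $\int$ to the part of the equation $\psi D''z=d''\psi z$ which is linear in $V$. The result is the given action of $\fn$ on $Z_1$, and (3) follows.
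\end{proof}

By the proposition, the subalgebras $\cM_k=A\otimes\Lambda Z_{\leq k}$ form a sequence of relative Sullivan algebras, starting from $\cM_0=A$. The part of $D$ which maps $Z_k$ into $A\otimes Z_k$ is the differential of the $A$-module
\[
\cL_k=C^*(\fg;Z_k)=A\otimes Z_k.
\]
Also $\cN=A\oplus(A\otimes Z_1)$ is an $A$-submodule of $\cM$. The restriction $\psi\co\cN\to\cE$ is a quasi-isomorphism, as one sees by filtering by degree in $A$ once more.

\begin{lemma}\label{projective}
For $k\geq2$, the projection $\cL_k\to\cL_k/K\cL_k=B\otimes Z_k$ has a left inverse in $\mathrm{D}(A)$.
\end{lemma}
\begin{proof}
Put $r=k(m+1)$. The elements of $\Q[\Sigma_r]$ whose action on $I^{\otimes r}$ factors through a $\fg$-module of the form $P\otimes N$ form a two-sided ideal. Let $\tau$ denote the graded interchange of two factors. The $\fg$-linear map
\[
1+\tau-\Delta\circ(1\otimes\varepsilon)-\Delta\circ(\varepsilon\otimes1)\co P\otimes P\longrightarrow P\otimes P
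\]
takes values in $I\otimes I$, and it restricts to $1+\tau$ on $I\otimes I$. So our ideal contains $1+\tau$ for every transposition $\tau$. It therefore contains the kernel of the sign character.

Up to suspension, $F_k$ is the summand of $I^{\otimes r}$ cut out by the Dynkin idempotent $\sum c_\sigma\sigma\in\Q[\Sigma_k]$. Here $\sigma$ acts as $\mathrm{sgn}(\sigma)^{m-1}$ times a permutation of $k$ blocks of size $m+1$. That permutation has sign $\mathrm{sgn}(\sigma)^{m+1}$. So the sign character of $\Sigma_r$ takes the idempotent to $\sum c_\sigma$, which is zero for $k\geq2$. Hence the identity of $F_k$ factors through some map $f\co P\otimes N\to F_k$.

The map $(1\otimes f)(\Delta\otimes1)$ lifts $f$ through $\varepsilon\otimes1\co P\otimes F_k\to F_k$, so $\varepsilon\otimes1$ has a $\fg$-linear section. Dually, $A\otimes Z_k\to A\otimes O\otimes Z_k$ is a split injection of $A$-modules. The projection in the statement is this injection followed by the quasi-isomorphism obtained by tensoring (\ref{shapiro}) with $\cL_k$.
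\end{proof}

The next lemma is needed only for topological complexity. It is an algebraic form of the fact that the Reidemeister trace of the identity of a finite complex is carried by the constant loops.

\begin{lemma}\label{rigid}
Let $\fg=L\times L$. For every $\fg$-module $N$, the composite
\[
H^*(\fg;P\otimes N)\longrightarrow H^*(\fh;P\otimes N)\longrightarrow H^*\big(\fh;(P/\Q)\otimes N\big)
\]
is zero. Consequently the restriction map $H^*(\fg;I\otimes N)\to H^*(\fh;I\otimes N)$ is zero.
\end{lemma}
\begin{proof}
Let $q\co\fg\to\fh$ be the projection with kernel $\fn$. There is a $\fg$-linear isomorphism $U\fg\otimes_{U\fh}N\cong P\otimes N$ which is the identity on $1\otimes N$. Its source depends only on the restriction of $N$ to $\fh$. We may therefore suppose that $N=q^*N_0$ for an $\fh$-module $N_0$.

On derived categories, $q^*$ has the right adjoint $q_*=\mathrm{RHom}_{U\fn}(\Q,-)$, on which $\fh$ acts through the first factor of $L\times L$. Since $U\fn=UL$ is a tensor algebra on finitely many generators, $\Q$ has a semifree $U\fn$-resolution with a finite basis in homological degrees $\geq0$. Put $C=q_*P$. Because the basis is finite, the natural map $C\otimes N_0\to q_*(P\otimes q^*N_0)$ is an isomorphism. Hence every class in $H^*(\fg;P\otimes N)$ comes from $H^*(\fg;q^*C\otimes N)$ by way of the counit $q^*C\to P$.

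Now $P=UL$, with one factor of $L\times L$ acting on each side. So $C$ is represented by the dual of the resolution above. This is a finitely generated semifree $U\fh$-module with basis in homological degrees $\leq0$. But $P/\Q$ lies in homological degrees $\geq1$. Thus every map $C\to P/\Q$ in the derived category of $\fh$-modules is zero. Applying this to the restriction of the counit proves the first statement. The second follows because $I\to P/\Q$ is an isomorphism of $\fh$-modules.
\end{proof}

\section{Rational sections}

We now study sections of the rational model with coefficients in a commutative $\Q$-algebra $R$, concentrated in degree zero.

\begin{defn}
An {\em $R$-section of order $k$} is a map of differential graded $A$-algebras $\varphi\co\cM_k\to A\otimes R$. It is {\em pointed} if $\varphi(Z_{\leq k})\subseteq K\otimes R$.
\end{defn}

Two extensions to order $k$ of a section of order $k-1$ differ on $Z_k$ by a cocycle of degree zero in $\Hom_A(\cL_k,A\otimes R)$. Conversely, adding such a cocycle to one extension gives another. The same holds for pointed sections, with $K$ in place of $A$.

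\begin{prop}\label{extend}
For $k\geq2$, every pointed $R$-section $\varphi$ of order $k-1$ extends to a pointed $R$-section of order $k$.
\end{prop}
\begin{proof}
We extend scalars to $R$ throughout, and omit $R$ from the notation. The plan is to linearise $D$ at $\varphi$, show that the resulting module splits, and then solve a linear equation in it.

{\em Step 1: the linearisation.} Let $\cL=A\otimes Z_{\leq k}$. On the subcomplex $\cM'=\cM_{k-1}\oplus(A\otimes Z_k)$ of $\cM$, define an $A$-linear map $\partial\co\cM'\to\cL$ by $\partial(1)=0$ and
\[
\partial(z_1\cdots z_l)=\sum_i\varphi(z_1)\cdots\varphi(z_{i-1})\,z_i\,\varphi(z_{i+1})\cdots\varphi(z_l).
\]
Put $dz=\partial Dz$ for $z\in Z_{\leq k}$, and extend $d$ to $\cL$ by the Leibniz rule. Since $\varphi$ is a chain map we have $d\partial=\partial D$, and hence $d^2=0$. The submodules $\cL_{\leq j}=A\otimes Z_{\leq j}$ filter $\cL$, with quotients $\cL_j$.

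Each monomial of $D''z$ has at least two factors, and $\varphi$ is pointed, so $\partial D''z\in K\cL$. Therefore the projections
\begin{equation}\label{projections}
\cL\longrightarrow B\otimes Z_j\qquad(j\leq k)
\end{equation}
are chain maps.

Let $\nu$ be the derivation of $\cM$ which multiplies each monomial by its length, and put $\dot D=D\nu-\nu D$. This is a derivation which vanishes on $A$ and anticommutes with $D$. By Proposition \ref{model}, if $z\in Z_j$ then $\dot Dz$ is a sum of monomials of length less than $j$, each with at least $m+1$ factors. So the formula
\[
\chi(z)=\varphi(\dot Dz)\qquad(z\in Z_{\leq k})
\]
defines an $A$-linear map $\chi\co\cL\to K^{m+1}$ of degree one. We have $\chi\partial=\varphi\dot D$ on $\cM'$. Hence
\[
d\chi(z)=\varphi(D\dot Dz)=-\varphi(\dot DDz)=-\chi(dz),
\]
so that $\chi$ is a cocycle. Now $K^{m+1}$ is contained in the acyclic module $\cI$ of Lemma \ref{acyclic}. Thus there is an $A$-linear map $\theta\co\cL\to\cI$ of degree zero with
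\begin{equation}\label{theta}
d\theta-\theta d=\chi.
\end{equation}

{\em Step 2: the inclusion $\cL_{\leq k-1}\to\cL$ has a left inverse in $\mathrm{D}(A)$.} First consider $\cL_1$. For $z\in Z_1$ we have $Dz=dz+\chi(z)$ in $\cN$. So the restriction of $\psi$ to $A\otimes Z_1$ satisfies the same equation (\ref{theta}) as $\theta$, and $\psi-\theta\co\cL_1\to\cE$ is a chain map. Its composite with the quasi-isomorphism $\cE\to\cE/\cI$ is the reduction of $\psi$. This kills $K\otimes Z_1$, which lies in weights $>m$. Hence, in $\mathrm{D}(A)$, the map $\psi-\theta$ factors through $B\otimes Z_1$. By (\ref{projections}) it extends over $\cL$.

Pass to the quotient $\cE/A$. There $\theta$ becomes a chain map defined on all of $\cL$, because $\chi$ takes values in $A$. It follows that the quasi-isomorphism $\psi\co\cL_1=\cN/A\to\cE/A$ extends over $\cL$ in $\mathrm{D}(A)$. This gives a retraction $r_1\co\cL\to\cL_1$.

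For $2\leq j<k$, let $r_j\co\cL\to\cL_j$ be the projection (\ref{projections}) followed by the left inverse from Lemma \ref{projective}. It factors through $\cL/\cL_{\leq j-1}$, and is the identity on the submodule $\cL_j$ of this quotient. By induction over the filtration, $(r_1,\ldots,r_{k-1})$ restricts to an isomorphism $\cL_{\leq k-1}\to\cL_1\oplus\cdots\oplus\cL_{k-1}$ in $\mathrm{D}(A)$. This completes Step 2.

As a consequence, every cocycle in $\Hom_A(\cL_{\leq k-1},K)$ extends to a cocycle in $\Hom_A(\cL,K)$. Indeed, restriction is surjective both on cohomology and on cochains.

{\em Step 3: $\chi$ is a coboundary in $\Hom_A(\cL,K)$.} Let $\cE^+$ be the kernel of the surjection $\cE\to B$ given by reduction modulo $K$ and $\ev$. It contains everything of positive weight, and in particular $\cI$. So by (\ref{theta}), $\chi$ is a coboundary in $\Hom_A(\cL,\cE^+)$. Put $\cN^+=K\oplus(A\otimes Z_1)$. By the five lemma $\psi\co\cN^+\to\cE^+$ is a quasi-isomorphism, so $\chi$ is a coboundary in $\Hom_A(\cL,\cN^+)$. Finally, $\varphi$ restricts to a chain map $\cN^+\to K$ which is the identity on $K$.

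{\em Step 4: the extension.} Define an $A$-linear map $u\co\cL_{\leq k-1}\to K$ by $u(z)=\varphi(\nu z)$. Then $u\partial=\varphi\nu$ on $\cM_{k-1}$, and so $du-ud=\chi$ on $\cL_{\leq k-1}$. By Step 3 there is also a map $u'\co\cL\to K$ with $du'-u'd=\chi$. The cocycle $u-u'$ on $\cL_{\leq k-1}$ extends over $\cL$, by Step 2. Hence $u$ extends to a map $\cL\to K$ which still satisfies $du-ud=\chi$.

For $z\in Z_k$ put $\varphi(z)=u(z)/k\in K$. Then $u\partial=\varphi\nu$ on all of $\cM'$, and
\[
k\,d\varphi(z)=u(\partial Dz)+\chi(z)=\varphi(\nu Dz+\dot Dz)=\varphi(D\nu z)=k\,\varphi(Dz).
\]
So the extended algebra map commutes with the differentials, as required.
\end{proof}

\begin{lemma}\label{pointed}
Every $R$-section $\varphi$ of finite order is homotopic, relative to $A$, to a pointed one.
\end{lemma}
\begin{proof}
In the case of category $B=\Q$, and every section is pointed for degree reasons. So let $\fg=L\times L$. Suppose that $\varphi$ is pointed on $Z_{\leq k-1}$. Then the reduction of $\varphi|_{Z_k}$ modulo $K$ is a cocycle
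\[
\beta\in\Hom_A(\cL_k,B\otimes R)=C^*(\fh;sF_k\otimes R).
\]
We claim that $\beta$ is a coboundary.

Suppose that $k\geq2$. By Proposition \ref{extend} there is a pointed section $\varphi'$ of order $k$ which agrees with $\varphi$ on $\cM_{k-1}$. Then $\beta$ is the restriction to $\fh$ of the cocycle $\varphi-\varphi'\in C^*(\fg;sF_k\otimes R)$. The coefficient module is a summand of one of the form $I\otimes N$, so the claim follows from Lemma \ref{rigid}.

Suppose that $k=1$. The maps $\varphi|_{\cN}$ and $\psi\co\cN\to\cE$ determine a map $\cE\to A\otimes R$ in $\mathrm{D}(A)$. Restrict it to the submodule $A\otimes O^{\otimes(m+1)}\,dt_1\cdots dt_m$. This gives a class
\[
\gamma\in H^*(\fg;P^{\otimes(m+1)}\otimes R).
\]
Modulo $K$, the quasi-isomorphism $\cN\to\cE$ has the left inverse $(\ev,\int)$. On our submodule $\ev$ is zero, and $\int$ is dual to the inclusion $I^{\otimes(m+1)}\subseteq P^{\otimes(m+1)}$. So the restriction of $\gamma$ to $\fh$ is the image of $[\beta]$ under this inclusion. The composite $I^{\otimes(m+1)}\to(P/\Q)\otimes P^{\otimes m}$ is a split injection of $\fh$-modules, and Lemma \ref{rigid} gives $[\beta]=0$.

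By the claim, there is an element $\eta\in\Hom_A(\cL_k,A\otimes R)$ of degree $-1$ whose coboundary reduces to $\beta$. Define a map $\cM_k\to A\otimes R\otimes\Lambda(t,dt)$ by $\varphi$ on $\cM_{k-1}$ and by $\varphi-[d,t\eta]$ on $Z_k$. This is a homotopy from $\varphi|_{\cM_k}$ to a pointed section. It extends over the remaining generators, by the homotopy extension property of relative Sullivan algebras. Induction on $k$ completes the proof.
\end{proof}

Write $[\cM,A\otimes R]_A$ for the set of homotopy classes, relative to $A$, of maps of $A$-algebras.

\begin{thm}\label{surjective}
If $R\to R'$ is a surjection of non-zero commutative $\Q$-algebras, then $[\cM,A\otimes R]_A\to[\cM,A\otimes R']_A$ is surjective.
\end{thm}
\begin{proof}
Since $H^i(A)=0$ for $i>n$, generators of degree greater than $n$ do not affect these sets. So we may replace $\cM$ by $\cM_{n+1}$. By Lemma \ref{pointed} it suffices to lift a pointed $R'$-section $\varphi'$, and we do this one order at a time.

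Suppose that we have a pointed lift of order $k-1$. We first show that it has a pointed extension $\varphi$ of order $k$. For $k\geq2$ this is Proposition \ref{extend}. For $k=1$ the equations on $\varphi|_{Z_1}$ are affine linear with rational coefficients. So we get a solution over $\Q$ by applying a $\Q$-linear retraction $R'\to\Q$ to $\varphi'|_{Z_1}$.

The image of $\varphi$ differs from $\varphi'$ by a cocycle in $\Hom_A(\cL_k,K\otimes R')$. A $\Q$-linear section of $R\to R'$ lifts this to a cocycle in $\Hom_A(\cL_k,K\otimes R)$. Correcting $\varphi$ by the lifted cocycle gives a pointed lift of order $k$.
\end{proof}

\section{Polynomial equations}

In this section we turn the lifting problem of Lemma \ref{lifting} into a system of equations over $\Z$, whose solutions in $\Q$-algebras are governed by Theorem \ref{surjective}. The letter $R$ now denotes $\Z$, $\Z_{(p)}$, the ring $\Z_p$ of $p$-adic integers, or a commutative $\Q$-algebra.

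Let $\Gamma$ be a finitely generated torsion-free nilpotent group. A Mal'cev basis identifies $\Gamma$ with $\Z^r$ as a set. By a theorem of Hall \cite{Hal}, products and powers are then given by integer-valued polynomials with rational coefficients. The same is therefore true of homomorphisms between such groups. These polynomials define a group $\Gamma^R$ with underlying set $R^r$, functorially in $\Gamma$ and $R$.

For $R=\Z_{(p)}$, $\Z_p$ and $\Q$, the group $\Gamma^R$ is the $p$-localisation, $p$-completion and rationalisation of $\Gamma$ respectively. These three functors are exact on finitely generated nilpotent groups \cite[Chapters V and VI]{BK}. For a $\Q$-algebra $R$, the logarithm identifies $\Gamma^R$ naturally with $\mathrm{Lie}(\Gamma^\Q)\otimes R$.

For a finite $1$-reduced simplicial set $S$, let $GS$ be its Kan loop group. This is free of finite rank in each degree. Curtis \cite{Cur} proved that the term $\gamma_cGS$ of its lower central series is $\lfloor\log_2c\rfloor$-connected. Fix $c=2^{n+3}$, and put
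\[
\Gamma_S=GS/\gamma_cGS,\qquad S(R)=\overline W(\Gamma_S^R),
\]
where $\overline W$ is the simplicial classifying space. Then $S(R)$ is a simply-connected Kan complex. The natural map $S\to S(\Z)$ induces isomorphisms on homotopy groups in degrees $\leq n+3$. By exactness, $\pi_*S(R)=\pi_*S(\Z)\otimes R$ for $R=\Z_{(p)}$, $\Z_p$ and $\Q$. So these three rings give the $p$-localisation, $p$-completion and rationalisation of $S(\Z)$.

Let $\cF(R)$ be the homotopy fibre of
\[
\Map\big(Y,T(R)\big)\longrightarrow\Map\big(Y,\Pi(R)\big)
\]
over the diagonal $Y\to\Pi\to\Pi(R)$. Let $\cS(R)$ be its set of vertices. An element of $\cS(R)$ is a simplicial map $Y\to T(R)$, together with a simplicial homotopy $Y\times\Delta^1\to\Pi(R)$ from its image to the diagonal.

\begin{prop}\label{equations}
From $X$ and $m$ one can compute finitely many polynomials $f_i\in\Z[x_1,\ldots,x_N]$ such that $\cS(R)$ is their set of common zeros in $R^N$, for every $R$. For $R=\Z$, $\Z_{(p)}$ and $\Z_p$ respectively, $\cS(R)$ is non-empty if and only if the diagonal $Y\to\Pi$ lifts up to homotopy to $T$ integrally, after $p$-localisation, and after $p$-completion.
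\end{prop}
\begin{proof}
The variables are the coordinates of the images of the non-degenerate simplices of $Y$ and $Y\times\Delta^1$. The equations express compatibility with the face maps and the conditions at the two ends of the homotopy. They are polynomial by Hall's theorem, and can be computed using the Baker-Campbell-Hausdorff formula. We may clear denominators, since $R$ is torsion-free. The second statement holds because $Y$ has dimension $n$, while $T\to T(\Z)$ and $\Pi\to\Pi(\Z)$ induce isomorphisms on homotopy groups in degrees $\leq n+3$.
\end{proof}

To compare this with section 4, let $\cA(S)\subseteq\APL(S(\Q))$ consist of the forms whose values on $q$-simplices are given, for each $q$, by an element of $\Omega(\Delta^q)\otimes\mathcal{O}_q$. Here $\mathcal{O}_q$ is the ring of polynomial functions on the affine space $S(\Q)_q$.

\begin{lemma}\label{forms}
The restriction map $\cA(S)\to\APL(S(\Z))$ is a quasi-isomorphism.
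\end{lemma}
\begin{proof}
The two algebras are the Thom-Sullivan algebras of the cosimplicial rings of polynomial functions and of all rational-valued functions on $S(\Z)$. Integration is a quasi-isomorphism from a Thom-Sullivan algebra to the corresponding cochain complex \cite{BG}. So we must compare polynomial cochains with all cochains on $\overline W\Gamma$, where $\Gamma=\Gamma_S$.

Let $W\Gamma\to\overline W\Gamma$ be the universal bundle. Consider the bisimplicial set $(W\Gamma)_q\times\Gamma_q^r$, which for fixed $q$ is the nerve of the action groupoid. For fixed $q$ it is homotopy equivalent to the set $(\overline W\Gamma)_q$. For fixed $r$ it is homotopy equivalent to $\Gamma^r$. Both equivalences come from extra degeneracies given by polynomials. So, for either kind of cochain, we may replace $\overline W\Gamma$ by the bisimplicial set $\Gamma_q^r$.

It now suffices to know that polynomial group cochains compute $H^*(\Gamma_q;\Q)$ for each $q$. This is the classical isomorphism between the cohomology of a unipotent algebraic group and that of a lattice in it \cite{Hoc}, \cite{Nom}. (It reduces to the case of $\Z$ by the Hochschild-Serre spectral sequences of a central series.)
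\end{proof}

\begin{prop}\label{compare}
There is a bijection $\pi_0\cF(R)\cong[\cM,A\otimes R]_A$, natural in the commutative $\Q$-algebra $R$.
\end{prop}
\begin{proof}
For a Sullivan algebra $M$, put $\langle M\rangle_R=\Hom(M,\Omega(\Delta^\bullet)\otimes R)$. This construction takes relative Sullivan algebras to Kan fibrations and quasi-isomorphisms to weak equivalences. For a simply-connected minimal algebra $\Lambda U$ one has $\pi_i\langle\Lambda U\rangle_R=\Hom(U^i,R)$, by the same induction over generators as for $R=\Q$ in \cite{BG}.

Let $M_S\to\cA(S)$ be a Sullivan model. Evaluating polynomial forms at the simplices of $S(R)$ gives a map $S(R)\to\langle M_S\rangle_R$, natural in $R$. We claim that it is a weak equivalence. For $R=\Q$ both spaces are rationalisations of $S(\Z)$, by Lemma \ref{forms}. In general, the logarithm gives a natural isomorphism $\pi_iS(R)\cong\pi_iS(\Q)\otimes R$. So on $\pi_i$ we have a natural homomorphism $\pi\otimes R\to\pi'\otimes R$, where $\pi$ and $\pi'$ are finite-dimensional $\Q$-vector spaces. By Yoneda's lemma it is a polynomial map. An additive polynomial map in characteristic zero is linear, so the claim follows from the case $R=\Q$.

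Choose the models compatibly, with $M_T$ a relative Sullivan algebra over $M_\Pi$. Then $\cF(R)$ is naturally equivalent to the fibre of $\Map(Y,\langle M_T\rangle_R)\to\Map(Y,\langle M_\Pi\rangle_R)$. As $Y$ is finite, adjunction identifies the components of this fibre with the homotopy classes of maps of $\APL(Y)$-algebras
\[
\APL(Y)\otimes_{M_\Pi}M_T\longrightarrow\APL(Y)\otimes R.
\]
The source is a relative Sullivan model of the homotopy pullback $E'\to Y$ of $T(\Z)\to\Pi(\Z)$.

By Lemma \ref{lifting} there is a map $E\to E'$ over $Y$. It induces isomorphisms on the homotopy groups of the fibres in degrees $\leq n+2$. So a model of $E$ is obtained from one of $E'$ by adjoining generators of degree greater than $n$, and this does not change the set of homotopy classes. Finally, that set is unchanged on replacing $\APL(Y)\to\APL(E)$ by the weakly equivalent map $A\to\cM$, given by Lemma \ref{join} and Proposition \ref{model}. All these identifications are natural in $R$.
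\end{proof}

\begin{thm}\label{retract}
Suppose that $\cS(R)$ is non-empty for some non-zero $\Q$-algebra $R$. Then there are polynomials $\rho=(\rho_1,\ldots,\rho_N)$ in $\Q[x_1,\ldots,x_N]$ which define a retraction of $R^N$ onto $\cS(R)$ for every commutative $\Q$-algebra $R$.
\end{thm}
\begin{proof}
Let $R_0=\Q[x_1,\ldots,x_N]$, and let $R_1$ be its quotient by the polynomials $f_i$. By hypothesis $R_1\neq0$. The homomorphisms $\Gamma_S^{R_0}\to\Gamma_S^{R_1}$ are surjective, so the maps $S(R_0)\to S(R_1)$ are Kan fibrations. Hence the induced map of homotopy fibres $\cF(R_0)\to\cF(R_1)$ is a Kan fibration. It is surjective on components, by Theorem \ref{surjective} and Proposition \ref{compare}. It is therefore surjective on vertices.

Lift the tautological solution $(x_1,\ldots,x_N)\in\cS(R_1)$ to $\rho\in\cS(R_0)$. Then $f_i(\rho)=0$ for all $i$, and $\rho_j\equiv x_j$ modulo the $f_i$. These two conditions say that $\rho$ is a retraction.
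\end{proof}

\begin{cor}\label{hasse}
If $\cS(\Z_p)$ is non-empty for every prime $p$, then $\cS(\Z)$ is non-empty.
\end{cor}
\begin{proof}
Since $\cS(\Q_2)$ is non-empty, Theorem \ref{retract} provides a retraction $\rho$. For each of the finitely many primes $p$ dividing a denominator of $\rho$, choose $a_p\in\cS(\Z_p)$. Then $\rho(a_p)=a_p$ lies in the open subset $\Z_p^N$ of $\Q_p^N$. By the Chinese remainder theorem, there is a point $a\in\Z^N$ so close to each $a_p$ that $\rho(a)\in\Z_p^N$ for all these primes. At every other prime $\rho(a)$ is automatically integral. Hence $\rho(a)\in\cS(\Q)\cap\Z^N=\cS(\Z)$.
\end{proof}

\begin{rem}
For general equations the conclusion is false. For instance, $(2x-1)(3x-1)=0$ has a solution in every $\Z_{(p)}$, but none in $\Z$.
\end{rem}

\section{Localisation and computation}

We can now prove the results stated in the introduction.

\begin{thm}\label{local}
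Let $X$ be a simply-connected finite complex. Then
\[
\TC(X)=\max_p\TC(X_{(p)})\qquad\mbox{and}\qquad\cat(X)=\max_p\cat(X_{(p)}).
\]
\end{thm}
\begin{proof}
By Lemma \ref{reduced} we may take $X$ to be a finite $1$-reduced simplicial set. Let $m\geq1$. We have $\cS(\Z)\subseteq\cS(\Z_{(p)})\subseteq\cS(\Z_p)$. So by Corollary \ref{hasse}, $\cS(\Z)$ is non-empty if and only if every $\cS(\Z_{(p)})$ is non-empty. By Lemma \ref{lifting} and Proposition \ref{equations}, this says that $\TC(X)\leq m+1$ if and only if $\TC(X_{(p)})\leq m+1$ for all $p$. The case $m=0$ was treated in section 2. The argument for category is the same.
\end{proof}

\begin{cor}\label{genus}
Let $X$ and $X'$ be simply-connected finite complexes whose $p$-completions are homotopy equivalent for every prime $p$. Then $\TC(X)=\TC(X')$ and $\cat(X)=\cat(X')$. In particular this holds if $X$ and $X'$ lie in the same Mislin genus.
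\end{cor}
\begin{proof}
By Proposition \ref{equations} and Corollary \ref{hasse}, the lifting problem of Lemma \ref{lifting} is solvable if and only if all its $p$-completions are. As noted in section 2, these depend only on the $p$-completions of $X$.
\end{proof}

\begin{thm}\label{algorithm}
There is an algorithm which, given a simply-connected finite simplicial complex $X$, computes $\TC(X)$ and $\cat(X)$.
\end{thm}
\begin{proof}
If the reduced homology of $X$ vanishes, both invariants equal $1$. Otherwise apply Lemma \ref{reduced}, and for $m=1,2,\ldots$ in turn compute the equations of Proposition \ref{equations}. For each $m$ run two searches in parallel. The first looks for an integer solution. The second looks for a prime power modulo which there is no solution.

If the second search never succeeds, then $\cS(\Z_p)$ is non-empty for every $p$, by compactness of $\Z_p^N$. In that case the first search succeeds, by Corollary \ref{hasse}. So exactly one of the searches succeeds, and we learn whether the invariant is at most $m+1$. The answer is yes once $m\geq2\dim X$, so the procedure terminates.
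\end{proof}

Theorem \ref{local} allows upper bounds to be proved by different constructions at different primes, with no compatibility between them. For example, Grant \cite[Theorem 3.1]{Gra} showed that a fibration $X\times X\to W$ with path-connected base and fibre $F$ gives $\TC(X)\leq\cat(W)\cdot\TC_X(F)$. Here $\TC_X(F)$ is the sectional category of the restriction of the free path fibration to $F$. It is now enough for such fibrations to exist locally.

\begin{cor}
Let $X$ be a simply-connected finite complex. Suppose that for each prime $p$ there is a fibration $X_{(p)}\times X_{(p)}\to W_p$ with path-connected base and fibre $F_p$. Then
\[
\TC(X)\leq\sup_p\ \cat(W_p)\cdot\TC_{X_{(p)}}(F_p).
\]
\end{cor}

\begin{exam}
Let $r\geq3$. Glue the localisation of $SU(r)$ away from $2$ to the localisation of $S^3\times S^5\times\cdots\times S^{2r-1}$ at $2$, using any rational equivalence. The result $X$ is simply-connected with finitely generated homology, so it is homotopy equivalent to a finite complex. It is not an H-space, since $S^5_{(2)}$ is not.

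We have $\TC(SU(r))=\cat(SU(r))=r$ (see \cite{Gra}, \cite{Sin}). The product of spheres also has topological complexity $r$ \cite{Far}. Theorem \ref{local} gives $\TC(X)\leq r$, and the rational cup-length gives $\cat(X)\geq r$. Hence $\TC(X)=\cat(X)=r$, however the gluing is done.
\end{exam}

\begin{rem}
Theorems \ref{local} and \ref{algorithm} and Corollary \ref{genus} also hold for the sequential topological complexities $\TC_r(X)=\secat(X^r,\triangle(X))$. One takes $\fg=L^r$, with $\fh$ the diagonal and $\fn=0\times L^{r-1}$. Only the last paragraph of the proof of Lemma \ref{rigid} changes. The counit is now a tensor product of $r-1$ copies of the counit considered there. Over $\fh$ each of these factors through $\Q$, and hence so does their product.
\end{rem}

\begin{rem}
We have no useful bound on the running time of the algorithm. We also do not know whether Theorem \ref{algorithm} extends to complexes with finite or nilpotent fundamental group.
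\end{rem}

\end{document}
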